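\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\fraks}{\mathfrak{s}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\Spinc}{\mathrm{Spin}^{c}}

\title[Yamabe invariants of blown-up ruled surfaces]{Yamabe invariants of blown-up ruled surfaces from local coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
LeBrun determined the Yamabe invariants of the K\"ahler surfaces of non-negative Kodaira dimension, and that of $\CP^2$. We show that the one-point blow-up of every irrational ruled surface has Yamabe invariant $12\sqrt2\pi$, which is strictly less than the invariant of the ruled surface itself. We also compute the Yamabe invariants of $4$-manifolds with many other fundamental groups.
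\end{abstract}

\maketitle

\section{Introduction}

C.~LeBrun \cite{L2} computed the Yamabe invariant of every compact K\"ahler surface of non-negative Kodaira dimension, and found that blowing up does not change it. For the remaining K\"ahler surfaces, the rational and ruled ones, the invariant is positive, and finding its value is a long-standing problem (see \cite{L3,L4}). The only such surface for which we know of a computation in the literature is $\CP^2$, whose invariant is $12\sqrt2\pi$ \cite{L1}. M.~Gursky and LeBrun \cite{GL} reproved this with a $\Spinc$ Dirac operator. Their upper bound needs a definite intersection form, so it applies to no other K\"ahler surface.

In this paper we show that definiteness of the intersection form with local coefficients is enough, and we prove a lower bound to match. The outcome is the following computation.

\begin{theo}\label{main1}
Let $X$ be a smooth $4$-manifold of the form
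\[
\CP^2\,\#\,p(S^1\times S^3)\,\#\,R_1\#\cdots\# R_q,
\]
where
\begin{itemize}
\item each $R_j$ is an oriented $S^2$-bundle over a closed oriented surface of positive genus; and
\item $p,q\geq0$.
\end{itemize}
Then $\Y(X)=12\sqrt2\pi$. If $p+q>0$, no conformal class on $X$ attains this value.
\end{theo}

Here $\Y(X)=\sup_{[g]}Y(X,[g])$ is the \emph{Yamabe invariant}, and
\[
Y(X,[g])=\inf_{\hat g\in[g]}\frac{\int_X s_{\hat g}\,d\mu_{\hat g}}{\mathrm{Vol}(X,\hat g)^{1/2}}
\]
is the \emph{Yamabe constant} of a conformal class, $s$ being the scalar curvature. Neither depends on an orientation. For complex surfaces we obtain:

\begin{cor}\label{cor:ruled}
Let $S$ be a $\CP^1$-bundle over a compact Riemann surface of positive genus, and let $S_k$ be a $k$-fold blow-up of $S$. Then
\[
\Y(S_1)=12\sqrt2\pi<\Y(S).
\]
In particular, the Yamabe invariant is not a birational invariant of projective surfaces. For $k=2,3$, we have
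\[
12\sqrt2\pi\leq\Y(S_k)\leq4\pi\sqrt{2k+16}<\Y(S^4).
\]
\end{cor}

\begin{rem}
These statements are related to earlier work as follows.
\begin{enumerate}
\item The value in Theorem~\ref{main1} for $q=0$ is due to Gursky and LeBrun \cite{GL}. It shows that blowing up changes the invariant of the non-K\"ahler surface $S^1\times S^3$. For $q>0$ the intersection form of $X$ is indefinite, with $b_-(X)=q$.
\item Fr\o yshov \cite{Fr} and Nakamura \cite{Na} studied intersection forms with local coefficients by gauge theory. We use the local systems on $S^2\times\Sigma$ with vanishing second cohomology that appear in \cite{Na} and \cite{KN}. Ishida, Matsuo and Nakamura \cite{IMN} used such systems to compute non-positive Yamabe invariants.
\end{enumerate}
\end{rem}

Theorem~\ref{main1} is a special case of a result which allows many other fundamental groups. By a \emph{local system} we always mean a flat real line bundle with holonomy in $\{\pm1\}$, possibly trivial. By a \emph{$2$-handlebody} we mean a compact connected oriented smooth $5$-manifold built from handles of index at most $2$.

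\begin{theo}\label{main2}
Let $X$ be a closed connected oriented smooth $4$-manifold.
\begin{enumerate}
\item If $\dim H^2(X;\ell)=1$ for some local system $\ell$, then $\Y(X)\leq12\sqrt2\pi$. If moreover $\ell$ is non-trivial, then $Y(X,[g])<12\sqrt2\pi$ for every metric $g$.
\item If $X=\CP^2\#\partial W$, where $W$ is a $2$-handlebody with $H_2(W;\ell)=0$ for some local system $\ell$ on $W$, then $\Y(X)=12\sqrt2\pi$.
\end{enumerate}
\end{theo}

\begin{cor}\label{cor:groups}
Let $G$ be a free product of finitely many groups, each of which is
\begin{itemize}
\item a cyclic group or the group of a knot in $S^3$; or
\item the fundamental group of a closed surface or of a rational homology $3$-sphere.
\end{itemize}
Then $G$ is the fundamental group of a closed oriented $4$-manifold whose Yamabe invariant is $12\sqrt2\pi$.
\end{cor}

Few positive Yamabe invariants have been computed. Kobayashi \cite{Ko} and Schoen \cite{Sc} showed that $\Y(S^1\times S^3)=\Y(S^4)=8\sqrt6\pi$. In dimension three, $\mathbb{RP}^3$ was treated by Bray and Neves \cite{BN}, and other spherical space forms in the recent preprints \cite{Lo,MWYZ}. As for lower bounds in dimension four, Petean and Ruiz \cite{PR} proved that $\Y(S^2\times\Sigma)>\frac23\Y(S^4)\approx41.0$ for every closed surface $\Sigma$. Ammann, Dahl and Humbert \cite{ADH3} proved that surgery on a circle preserves the inequality $\Y\geq38.9$. Our theorems need a bound of at least $12\sqrt2\pi\approx53.3$ in place of these numbers. We obtain it by transplanting test functions from the model spaces of surgery to $\CP^2$.

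We solve only part of the problem for rational and ruled surfaces. The invariants of $S$, of $S_k$ for $k\geq2$, and of the rational surfaces other than $\CP^2$ are not determined here.

Section~\ref{sec:prelim} fixes notation for the Yamabe functional and for double covers. In Section~\ref{sec:constraints} we bound Yamabe constants from above using harmonic spinors on a double cover. Section~\ref{sec:proof} establishes the lower bound and then proves the results stated above.

\section{Yamabe constants and double covers}\label{sec:prelim}

For a Riemannian $4$-manifold $(X,g)$ and a compactly supported function $u\in W^{1,2}(X)$, set
\[
E_g(u)=\int_X\bigl(6|du|^2+s_gu^2\bigr)\,d\mu_g,\qquad
Y(X,[g])=\inf_{u\neq0}\frac{E_g(u)}{\|u\|_{L^4}^2}.
\]
For closed $X$ this agrees with the definition in the introduction. Write $\Delta=d^*d$. If $\hat g=v^2g$, then
\begin{equation}\label{eq:conformal}
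s_{\hat g}=v^{-3}(6\Delta v+s_gv),\qquad E_{\hat g}(u)=E_g(vu),\qquad d\mu_{\hat g}=v^4d\mu_g .
\end{equation}
We shall use three classical facts.
\begin{itemize}
\item (Obata \cite{Ob}.) An Einstein metric on a closed manifold attains the Yamabe constant of its conformal class. The Fubini--Study metric has scalar curvature $24$ and volume $\pi^2/2$, so $Y(\CP^2,[g_{\FS}])=12\sqrt2\pi$.
\item (Aubin \cite{Au}.) If $X$ is closed, then for each $\varepsilon>0$ there is a constant $C$ such that, for all $u$,
\begin{equation}\label{eq:aubin}
E_g(u)\geq(8\sqrt6\pi-\varepsilon)\|u\|_{L^4}^2-C\|u\|_{L^2}^2 .
\end{equation}
\item (Kobayashi \cite{Ko}.) If $\Y(X_1),\Y(X_2)\geq0$, then
\begin{equation}\label{eq:kobayashi}
\Y(X_1\#X_2)\geq\min\{\Y(X_1),\Y(X_2)\}.
\end{equation}
Every connected sum of copies of $S^1\times S^3$ has invariant $8\sqrt6\pi$.
\end{itemize}

In the rest of this section and in the next, $X$ is closed, connected and oriented. Let $\ell$ be a non-trivial local system on $X$, let $\pi\colon\tilde X\to X$ be the associated double cover, and let $\tau$ be its deck transformation. The $(+1)$- and $(-1)$-eigenspaces of $\tau^*$ give an orthogonal decomposition
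\[
H^2(\tilde X;\R)=H^2(X;\R)\oplus H^2(X;\ell).
\]
Denote by $b_\pm^\ell(X)$ the numbers of positive and negative eigenvalues of the intersection form on the second summand. The decomposition gives $\sigma(\tilde X)=\sigma(X)+b_+^\ell(X)-b_-^\ell(X)$. The signature theorem gives $\sigma(\tilde X)=2\sigma(X)$, and so
\begin{equation}\label{eq:signature}
\sigma(\tilde X)=2\bigl(b_+^\ell(X)-b_-^\ell(X)\bigr).
\end{equation}

Let $Q(\tilde X)$ be the unimodular lattice $H^2(\tilde X;\Z)/\mathrm{torsion}$. An element $c\in Q(\tilde X)$ is \emph{characteristic} if $c\cdot x\equiv x\cdot x \pmod 2$ for all $x$. The first Chern class of a $\Spinc$ structure is characteristic, and two characteristic elements differ by an element of $2Q(\tilde X)$. Hence every characteristic element is the image of $c_1(\fraks)$ for some $\Spinc$ structure $\fraks$.

\begin{lem}\label{lem:even}
For every $x\in Q(\tilde X)$, the number $x\cdot\tau^*x$ is even.
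\end{lem}

\begin{proof}
Represent the Poincar\'e dual of $x$ by a map $j\colon\Sigma\to\tilde X$ of a closed oriented surface such that $\pi\circ j$ is an immersion with transverse double points. Then $j$ and $\tau\circ j$ are transverse. Their intersections are the pairs $(a,b)\in\Sigma\times\Sigma$ with $j(a)=\tau j(b)$. The map $(a,b)\mapsto(b,a)$ is an involution of this finite set, and it has no fixed point because $\tau$ has none.
\end{proof}

Finally, let $\fraks$ be a $\Spinc$ structure on $\tilde X$, and let $A$ be a unitary connection on $\det S^+$. The Dirac operator $D_A\colon\Gamma(S^+)\to\Gamma(S^-)$ has complex index $(c_1(\fraks)^2-\sigma(\tilde X))/8$. The Lichnerowicz formula reads $D_A^*D_A=\nabla_A^*\nabla_A+\frac s4+\frac12F_A^+\cdot$, and $|F_A^+\cdot\phi|=\sqrt2|F_A^+||\phi|$. Thus every $\phi\in\ker D_A$ satisfies
\begin{equation}\label{eq:lich}
0\geq\int_{\tilde X}\Bigl(4|\nabla_A\phi|^2+\bigl(s-2\sqrt2|F_A^+|\bigr)|\phi|^2\Bigr)\,d\mu .
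\end{equation}
If the metric is multiplied by $v^2$ and $A$ is kept fixed, the map $\phi\mapsto v^{-3/2}\phi$ identifies the two kernels.

\section{Constraints from local coefficients}\label{sec:constraints}

We begin with a version of the estimate of Gursky and LeBrun \cite{GL} for local coefficients. The choice of conformal factor in the proof goes back to Hijazi \cite{Hi}. The point is that the curvature of a suitable connection on $\tilde X$ changes sign under $\tau$, so that its norm is a function on $X$.

\begin{theo}\label{thm:constraint}
Let $\ell$ be a non-trivial local system on $X$ with $b_-^\ell(X)=0$. Suppose that a characteristic element $c\in Q(\tilde X)$ satisfies
\[
\tau^*c=-c\quad\text{and}\quad c^2\geq\sigma(\tilde X)+16 .
\]
Then $Y(X,[g])<4\pi\sqrt{c^2}$ for every metric $g$ on $X$.
\end{theo}

\begin{proof}
Note that $c^2\geq16$ by \eqref{eq:signature}. Lift $g$ to $\tilde X$, and let $\omega$ be the harmonic representative of $c$. Since $\tau$ is an orientation-preserving isometry, $\tau^*\omega=-\omega$. The anti-self-dual part of $\omega$ is then also harmonic and anti-invariant, so it vanishes because $b_-^\ell(X)=0$.

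Choose a $\Spinc$ structure whose first Chern class maps to $c$, and a connection $A$ on $\det S^+$ with $F_A=-2\pi i\omega$. The function $2\sqrt2|F_A|$ is $\tau$-invariant, so it descends to a Lipschitz function $f$ on $X$. As $\omega$ is self-dual,
\[
\int_Xf^2\,d\mu_g=\frac12\cdot8\cdot4\pi^2\int_{\tilde X}\omega\wedge\omega=16\pi^2c^2 .
\]

Suppose that $Y(X,[g])\geq4\pi\sqrt{c^2}=\|f\|_{L^2}$. Let $\lambda$ be the lowest eigenvalue of $6\Delta+s_g-f$ on $X$, and let $v$ be a positive eigenfunction. It is of class $C^2$ by Schauder theory. The Cauchy--Schwarz inequality gives
\[
\lambda\|v\|_{L^2}^2=E_g(v)-\int_Xfv^2\,d\mu_g\geq\bigl(Y(X,[g])-\|f\|_{L^2}\bigr)\|v\|_{L^4}^2\geq0 .
\]
Put $\hat g=v^2g$ and lift it to $\tilde X$. We have $|F_A|_{\hat g}=v^{-2}|F_A|_g$, so \eqref{eq:conformal} gives
\begin{equation}\label{eq:modified}
s_{\hat g}-2\sqrt2|F_A|_{\hat g}=\lambda v^{-2}\geq0 .
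\end{equation}

The index of $D_A$ is at least $2$, so there are two linearly independent positive harmonic spinors for $g$. Multiplying by $v^{-3/2}$ gives two for $\hat g$. These spinors and $\hat g$ are of class $C^2$, which suffices for \eqref{eq:lich}. By \eqref{eq:modified}, both spinors are parallel. They therefore form a parallel frame of the rank two bundle $S^+$. Hence $F_A=0$, which contradicts $c^2\geq16$.
\end{proof}

When $H^2(X;\ell)$ has dimension one, a suitable element $c$ always exists.

\begin{cor}\label{cor:rankone}
If $\ell$ is non-trivial and $\dim H^2(X;\ell)=1$, then $Y(X,[g])<12\sqrt2\pi$ for every $g$.
\end{cor}

\begin{proof}
Orient $X$ so that $b_+^\ell(X)=1$ and $b_-^\ell(X)=0$. Then $\sigma(\tilde X)=2$ by \eqref{eq:signature}. Let $e\in Q(\tilde X)$ be a primitive element spanning the $(-1)$-eigenspace of $\tau^*$. Then $e^2>0$, and $\tau^*$ is the reflection
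\[
\tau^*x=x-\frac{2\,x\cdot e}{e^2}\,e .
\]
By unimodularity, $x\cdot e=1$ for some $x\in Q(\tilde X)$, so $e^2$ divides $2$. Lemma~\ref{lem:even} shows that $e^2=-e\cdot\tau^*e$ is even. Thus $e^2=2$.

It follows that $x\cdot\tau^*x=x^2-(x\cdot e)^2$ for all $x$. By Lemma~\ref{lem:even} again, $e$ is characteristic. So is $c=3e$, and $c^2=18=\sigma(\tilde X)+16$. Theorem~\ref{thm:constraint} now gives $Y(X,[g])<4\pi\sqrt{18}=12\sqrt2\pi$.
\end{proof}

\begin{rem}\label{rem:trivial}
For trivial $\ell$, that is, when $b_2(X)=1$, the bound $Y(X,[g])\leq12\sqrt2\pi$ is that of \cite{GL}. To recover it, run the proof of Theorem~\ref{thm:constraint} on $X$ itself, oriented to be positive definite, with $c$ three times a generator. The index is $1$ and $\|f\|_{L^2}=12\sqrt2\pi$. If $Y(X,[g])>\|f\|_{L^2}$, then $\lambda>0$ in \eqref{eq:modified}, and \eqref{eq:lich} excludes all non-zero positive harmonic spinors.
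\end{rem}

\begin{cor}\label{cor:sum}
Let $N$ be a closed connected oriented $4$-manifold with $H^2(N;\ell)=0$ for some non-trivial local system $\ell$. Then
\[
\Y(k\CP^2\#N)\leq4\pi\sqrt{2k+16}\qquad\text{for all }k\geq1 .
\]
\end{cor}

\begin{proof}
The deck transformation acts trivially on $Q(\tilde N)$, so this lattice is even by Lemma~\ref{lem:even}. Extend $\ell$ to $X=k\CP^2\#N$. Then
\[
Q(\tilde X)=\Z^k\oplus Q(\tilde N)\oplus\Z^k,
\]
and $\tau^*$ exchanges the two copies of the standard lattice $\Z^k$. Hence $b_-^\ell(X)=0$ and $\sigma(\tilde X)=2k$. Let $a=(3,1,\dots,1)\in\Z^k$. The element $c=(a,0,-a)$ is characteristic and anti-invariant, and $c^2=2k+16$. Apply Theorem~\ref{thm:constraint}.
\end{proof}

\section{Proof of Theorems~\ref{main1} and \ref{main2}}\label{sec:proof}

It remains to bound Yamabe invariants from below. For $0\leq\kappa\leq1$, let $\HH^2_\kappa$ be the complete simply connected surface of curvature $-\kappa^2$. Let $g_\kappa$ be the product metric on $\HH^2_\kappa\times S^2$, where $S^2$ is the unit sphere. We need the following case of the surgery theorem of Ammann, Dahl and Humbert. The theorem is proved in \cite{ADH1}, and its constant is bounded below by the Yamabe constants of these model spaces in \cite{ADH2}; see also \cite{ADH3}.

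\begin{theo}[\cite{ADH1,ADH2}]\label{thm:adh}
If $X'$ is obtained from a closed $4$-manifold $X$ by surgery on an embedded circle, then
\[
\Y(X')\geq\min\Bigl\{\Y(X),\ \inf_{0\leq\kappa\leq1}Y(\HH^2_\kappa\times S^2,[g_\kappa])\Bigr\}.
\]
\end{theo}

To estimate the infimum, we write the Fubini--Study metric in a form that resembles $g_\kappa$. The complement of a point $P$ in $\CP^2$ is the normal bundle of the line opposite to $P$. Let $t\in[0,\pi/2)$ be the distance from this line. Let $\eta$ be the standard connection form of the Hopf bundle $S^3\to S^2$, so that $\eta$ has integral $2\pi$ on each fiber and $d\eta=\pm\frac12\mathrm{vol}_{S^2}$. Then
\[
g_{\FS}=dt^2+\tfrac14\cos^2t\;g_{S^2}+\sin^2t\cos^2t\;\eta^2 .
\]
Define $r\in[0,\infty)$ by $\tanh(r/2)=\sin t$, so that $dr=2\,dt/\cos t$. On $\CP^2\setminus\{P\}$, set
\begin{equation}\label{eq:h}
h=\frac4{\cos^2t}\,g_{\FS}=dr^2+g_{S^2}+L(r)^2\eta^2,\qquad L(r)=2\tanh(r/2).
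\end{equation}
In polar coordinates on $\HH^2_\kappa$, the model metric is
\begin{equation}\label{eq:gk}
g_\kappa=dr^2+g_{S^2}+L_\kappa(r)^2d\theta^2,\qquad L_\kappa(r)=\frac{\sinh\kappa r}{\kappa},\quad L_0(r)=r .
\end{equation}
Note that $L(r)<r\leq L_\kappa(r)$ for $r>0$. For a positive function $K$ of $r$, write
\[
U(K)=\frac{(\sqrt K)''}{\sqrt K}=\frac{K''}{2K}-\frac{(K')^2}{4K^2}.
\]

\begin{lem}\label{lem:potential}
For $0\leq\kappa\leq1$ and $r>0$, we have
\[
s_{g_\kappa}+6U(L_\kappa)\geq s_h+6U(L).
\]
\end{lem}

\begin{proof}
Put $T=\tanh(r/2)$. Then $L'/L=1/\sinh r$ and $L''/L=-(1-T^2)/2$. The scalar curvature of the circle bundle metric \eqref{eq:h} is
\[
s_h=2-\frac{2L''}{L}-\frac{L^2}{8}=3-\frac32T^2 .
\]
Therefore
\[
s_h+6U(L)=\frac32-\frac3{2\sinh^2r}.
\]
On the other side, $s_{g_\kappa}=2-2\kappa^2$ and $U(L_\kappa)=\kappa^2/4-1/(4L_\kappa^2)$, so
\[
s_{g_\kappa}+6U(L_\kappa)=2-\frac{\kappa^2}2-\frac3{2L_\kappa^2}.
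\]
The second expression minus the first equals
\[
\frac3{2r^2}\bigl(m(r)-m(\kappa r)\bigr),\qquad\text{where}\quad m(x)=\frac{x^2}3+\frac{x^2}{\sinh^2x},\quad m(0)=1 .
\]
It suffices to show that $m$ is non-decreasing on $[0,\infty)$. We compute
\[
m'(x)=\frac{2x}{3\sinh^3x}\bigl(\sinh^3x+3\sinh x-3x\cosh x\bigr).
\]
The last factor vanishes at $0$, and its derivative is $3\sinh x\,(\sinh x\cosh x-x)\geq0$.
\end{proof}

Define a continuous function $w\colon\CP^2\to[0,1]$ by $w=L(r)/r$, with $w=1$ on the line $\{r=0\}$ and $w(P)=0$. Set
\[
\Lambda=\inf_{0\neq\varphi\in W^{1,2}(\CP^2)}\frac{E_{g_{\FS}}(\varphi)}{\bigl(\int_{\CP^2}w\varphi^4\,d\mu_{\FS}\bigr)^{1/2}} .
\]

\begin{lem}\label{lem:Lambda}
We have $\Lambda>12\sqrt2\pi$.
\end{lem}

\begin{proof}
Since $w\leq1$, Obata's theorem gives $\Lambda\geq12\sqrt2\pi$. Suppose that equality holds, and take a minimizing sequence with $\|\varphi_n\|_{L^4}=1$. The numerators are at least $12\sqrt2\pi$ and the denominators are at most $1$. Hence
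\[
E_{g_{\FS}}(\varphi_n)\to12\sqrt2\pi\quad\text{and}\quad\int_{\CP^2}(1-w)\varphi_n^4\,d\mu_{\FS}\to0 .
\]
The sequence is bounded in $W^{1,2}$, so a subsequence converges in $L^2$ and almost everywhere. As $w<1$ almost everywhere, Fatou's lemma shows that the limit is $0$. Then \eqref{eq:aubin} gives $12\sqrt2\pi\geq8\sqrt6\pi$, which is false.
\end{proof}

\begin{lem}\label{lem:model}
For $0\leq\kappa\leq1$, we have $Y(\HH^2_\kappa\times S^2,[g_\kappa])\geq\Lambda$.
\end{lem}

\begin{proof}
Let $u$ be a smooth compactly supported function on $\HH^2_\kappa\times S^2$. We must show that $E_{g_\kappa}(u)\geq\Lambda\|u\|_{L^4}^2$.

First we reduce to the case that $u$ does not depend on $\theta$. For each $z\in S^2$, replace $u(\cdot,z)$ by the symmetric decreasing rearrangement of $|u(\cdot,z)|$ about the origin of $\HH^2_\kappa$. This preserves the $L^2$ and $L^4$ norms and the compactness of the support. By the P\'olya--Szeg\H o inequality, it does not increase the Dirichlet integral in the $\HH^2_\kappa$ directions. The Dirichlet integral in the $S^2$ directions is
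\[
\sum_{i=1}^3\lim_{\delta\to0}\delta^{-2}\|u\circ R^i_\delta-u\|_{L^2}^2,
\]
where $R^i_\delta$ rotates $S^2$ through the angle $\delta$ about the $i$-th axis. Rearrangement commutes with these rotations and does not increase $L^2$ distances, so this integral does not increase either. Since $s_{g_\kappa}$ is constant, $E_{g_\kappa}$ has not increased. After approximating in $W^{1,2}$ and averaging over $\theta$, we may assume that $u=u(r,z)$ is smooth.

Set $\rho=(L/L_\kappa)^{1/2}$, a smooth positive even function of $r$, and put $v=u/\rho$. By \eqref{eq:h}, we may regard $v(r,z)$ as a compactly supported Lipschitz function on $\CP^2\setminus\{P\}$ which is constant on the Hopf circles. On functions of $(r,z)$, the two metrics \eqref{eq:h} and \eqref{eq:gk} give the same expression $v_r^2+|d_zv|^2$ for $|dv|^2$. Their volume forms integrate such functions against
\[
2\pi L\,dr\,dz\quad\text{and}\quad2\pi L_\kappa\,dr\,dz
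\]
respectively, and $L=\rho^2L_\kappa$.

Differentiating $\sqrt L=\rho\sqrt{L_\kappa}$ twice gives
\[
\frac{(L_\kappa\rho')'}{L_\kappa\rho}=U(L)-U(L_\kappa).
\]
We integrate by parts in $r$. There is no boundary term, because $L_\kappa(0)=0$, and so
\[
\int_0^\infty u_r^2\,L_\kappa\,dr=\int_0^\infty\Bigl(v_r^2+\bigl(U(L_\kappa)-U(L)\bigr)v^2\Bigr)L\,dr .
\]
Together with Lemma~\ref{lem:potential}, this yields
\begin{equation}\label{eq:energy}
E_{g_\kappa}(u)=\int\Bigl(6|dv|_h^2+\bigl(s_{g_\kappa}+6U(L_\kappa)-6U(L)\bigr)v^2\Bigr)\,d\mu_h\geq E_h(v).
\end{equation}
Since $\rho^2\leq L/r=w$, we also have
\begin{equation}\label{eq:volume}
\int u^4\,d\mu_{g_\kappa}=\int\rho^2v^4\,d\mu_h\leq\int wv^4\,d\mu_h .
\end{equation}
The metric $h$ is conformal to $g_{\FS}$. By \eqref{eq:conformal} and the definition of $\Lambda$,
\[
E_h(v)\geq\Lambda\Bigl(\int wv^4\,d\mu_h\Bigr)^{1/2}.
\]
Combining this with \eqref{eq:energy} and \eqref{eq:volume} proves the lemma.
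\end{proof}

\begin{lem}\label{lem:handlebody}
Let $W$ be a $2$-handlebody. Then $\Y(\partial W)>12\sqrt2\pi$, and $\Y(k\CP^2\#\partial W)\geq12\sqrt2\pi$ for all $k\geq1$.
\end{lem}

\begin{proof}
The manifold $\partial W$ is obtained by finitely many surgeries on circles from $S^4$ or from a connected sum of copies of $S^1\times S^3$. Theorem~\ref{thm:adh} and Lemmas~\ref{lem:Lambda} and \ref{lem:model} give
\[
\Y(\partial W)\geq\min\{8\sqrt6\pi,\Lambda\}>12\sqrt2\pi .
\]
The second assertion follows from \eqref{eq:kobayashi}, since $\Y(\CP^2)\geq Y(\CP^2,[g_{\FS}])=12\sqrt2\pi$.
\end{proof}

We now put the upper and lower bounds together.

\begin{proof}[Proof of Theorem~\ref{main2}]
Part (1) is Corollary~\ref{cor:rankone} together with Remark~\ref{rem:trivial}.

For part (2), consider the exact sequence
\[
H^2(W;\ell)\to H^2(\partial W;\ell)\to H^3(W,\partial W;\ell).
\]
As $\ell$ is isomorphic to its dual, the first term is dual to $H_2(W;\ell)$. The last term is isomorphic to $H_2(W;\ell)$ by Lefschetz duality. Thus
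\begin{equation}\label{eq:vanishing}
H^2(\partial W;\ell)=0 .
\end{equation}
Extend $\ell|_{\partial W}$ to $X=\CP^2\#\partial W$. The Mayer--Vietoris sequence gives $H^2(X;\ell)\cong H^2(\CP^2;\R)\cong\R$. Hence $\Y(X)\leq12\sqrt2\pi$ by part (1), and Lemma~\ref{lem:handlebody} gives the opposite inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
The structure group of $R_j\to\Sigma_j$ reduces to $SO(3)$, so $R_j$ bounds a $D^3$-bundle over $\Sigma_j$. A handle decomposition of $\Sigma_j$ makes this bundle a $2$-handlebody. Let $W$ be the boundary connected sum of $D^5$, these $q$ bundles, and $p$ copies of $S^1\times D^4$. Then $X=\CP^2\#\partial W$, and $W$ is homotopy equivalent to a wedge of $p$ circles and the surfaces $\Sigma_j$.

Each $\Sigma_j$ has positive genus, so there is a local system $\ell$ on $W$ which is non-trivial on every circle and every surface of the wedge. Poincar\'e duality on the oriented surfaces gives
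\[
H_2(W;\ell)\cong\bigoplus_jH_2(\Sigma_j;\ell)\cong\bigoplus_jH^0(\Sigma_j;\ell)=0 .
\]
Therefore $\Y(X)=12\sqrt2\pi$ by Theorem~\ref{main2}(2). If $p+q>0$, the induced local system on $X$ is non-trivial, and Theorem~\ref{main2}(1) shows that the value is not attained.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ruled}]
Let $R$ be $S$ with the opposite orientation. It is an oriented $S^2$-bundle over the same surface, and $S_k$ with the opposite orientation is $k\CP^2\#R$. Theorem~\ref{main1} gives $\Y(S_1)=12\sqrt2\pi$.

By the preceding proof, $R=\partial W$ for a $2$-handlebody $W$ with $H_2(W;\ell)=0$, where $\ell$ is non-trivial on $R$. Lemma~\ref{lem:handlebody} gives $\Y(S)>12\sqrt2\pi$ and $\Y(S_k)\geq12\sqrt2\pi$. The upper bound for $\Y(S_k)$ follows from \eqref{eq:vanishing} and Corollary~\ref{cor:sum}. It is less than $\Y(S^4)=4\pi\sqrt{24}$ when $k\leq3$.
\end{proof}

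\begin{proof}[Proof of Corollary~\ref{cor:groups}]
Each free factor is the fundamental group of a finite complex $K$ of dimension at most $2$ with $H_2(K;\ell)=0$ for some local system $\ell$. For an orientable surface of positive genus, take the surface itself and any non-trivial $\ell$. In the other cases take $\ell$ trivial, and let $K$ be a point, a circle, the presentation complex of $\langle a\mid a^n\rangle$, a non-orientable surface, or a spine of the knot exterior or of the punctured rational homology sphere.

The wedge of these complexes has fundamental group $G$ and has the same property. It is homotopy equivalent to a $2$-handlebody $W$. Since $W$ is obtained from a collar of $\partial W$ by attaching handles of index at least $3$, we have $\pi_1(\partial W)\cong G$. Now apply Theorem~\ref{main2}(2) to $\CP^2\#\partial W$.
\end{proof}

\end{document}
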